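\documentclass[11pt]{amsart}
\usepackage[margin=3.1cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation}

\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\Cp{\mathbb C_p}
\def\cO{\mathcal O}\def\cN{\mathcal N}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\g{\mathfrak g}\def\B{\mathbf B}\def\BdR{B_{\rm dR}}\def\an{{\rm an}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Maps between $p$-adic curves and Euler factors of unramified covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
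Let $X$ and $Y$ be curves of genus at least 2 over a $p$-adic field, and consider their covers given by multiplication by $p^m$ on the Jacobians. We prove that if every irreducible representation of inertia in the $\ell$-adic cohomology of each cover of $Y$ occurs in the corresponding cover of $X$, then $X$ dominates $Y$ geometrically, provided the Jacobian of $Y$ does not reduce to a torus or, up to isogeny, to a power of an elliptic curve. With no such proviso, we deduce that a curve is geometrically determined by the degrees of the Euler factors of its unramified covers. No relation between the two Jacobians or the covering groups is assumed.
\end{abstract}

\maketitle

Curves of a given genus over a $p$-adic field give rise to only finitely many Weil--Deligne representations. T. and V. Dokchitser \cite{DD1,DD2} showed how to recover these from Euler factors, or from Frobenius traces, over extensions of the ground field. We show that the same discrete data, taken over unramified covers, recovers the curve itself and detects maps between curves. Over finite fields the analogous statements are a conjecture and a question of Sutherland and Voloch \cite[2.2, 2.4]{SV}. Here the information comes from wild inertia.

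Throughout, $K$ is a finite extension of $\Q_p$, with absolute Galois group $G_K$ and inertia group $I_K$, and $\ell\ne p$. The prime $p$ is arbitrary. A \emph{curve} over $K$ is smooth, projective, geometrically connected, of genus $g\ge2$, and comes with a $K$-rational base point, which embeds it in its Jacobian $J$. We write
$$
X_n=[n]^{-1}(X)\subset J .
$$
Geometrically, this is the maximal abelian unramified cover of $X$ of exponent $n$. It is again a curve, with base point $0$, so we can form $X_{n,n'}=(X_n)_{n'}$ and so on. Put $H^1(X)=H^1_{\text{\'et}}(X_{\bar K},\bar\Q_\ell)$.

By the \emph{reduction of $J$} we mean the semiabelian variety over $\bar\F_p$ given by its N\'eron model over a field where it is semistable. Call $X$ \emph{exceptional} if this is a torus or is isogenous to a power of an elliptic curve.

Our main result is a criterion for the existence of a map.

\begin{theorem}\label{maps}
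Let $X,Y$ be curves over $K$, with $Y$ not exceptional. Suppose that for infinitely many $m$, every irreducible constituent of the $I_K$-representation $H^1(Y_{p^m})$ occurs in $H^1(X_{p^m})$. Then there is a non-constant morphism $X\to Y$ over $\bar K$.
\end{theorem}

In the other direction, a non-constant pointed morphism $X\to Y$ over $K$ lifts to $X_{p^m}\to Y_{p^m}$, so it makes the hypothesis hold for every $m$.

The Euler factor of $X$ over a finite extension $F/K$ has degree
$$
d(X/F)=\dim H^1(X)^{I_F}.
$$
These integers alone are enough to identify a curve.

\begin{theorem}\label{iso}
Two curves $X,Y$ over $K$ are isomorphic over $\bar K$ in each of the following cases.
\begin{enumerate}
\item[(i)] $Y$ is not exceptional, and $d(X_{p^m}/F)=d(Y_{p^m}/F)$ for all $m$ and all finite $F/K$.
\item[(ii)] $d(X_{n,n',n''}/F)=d(Y_{n,n',n''}/F)$ for all $n,n',n''\ge1$ and all finite $F/K$.
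\end{enumerate}
\end{theorem}

Part (ii) has no hypothesis on the reduction. By \cite{DD2}, the degrees may be replaced by Frobenius traces over the fields where the covers are semistable. Localising at one prime, Theorem \ref{maps} also gives

\begin{corollary}
Let $X,Y$ be curves over a number field $k$, and suppose $Y$ is not exceptional at some prime above $p$. If for all $m$ every $k$-simple isogeny factor of $\Jac Y_{p^m}$ is an isogeny factor of $\Jac X_{p^m}$ over $k$, then there is a non-constant morphism $X\to Y$ over $\bar k$.
\end{corollary}

The proofs rest on two further results. The first computes the eigenvalues of inertia on $H^1(X_{p^m})$, up to roots of unity of bounded order.

\begin{notation*}
Suppose $J/K$ is semistable. Let $T=T_pJ$ and $T^*=\Hom(T,\Z_p(1))$. Let $J_1\subset J(\Cp)$ be the points of the formal group of the N\'eron model, and $T^\circ\subset T$ its Tate module, a direct summand as a $\Z_p$-module. The group $J_1$ is $p$-divisible and $J(\Cp)/J_1$ is torsion, so the logarithm extends to $\log\colon J(\Cp)\to\Lie J\otimes\Cp$.

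By Cartier duality, each $a\in T^*$ gives a homomorphism $e_a$ from the formal group to $\hat{\mathbb G}_m$ over $\cO_{\Cp}$ that induces $a$ on $T^\circ$. Its differential is a regular form $\omega_a\in H^0(X,\Omega^1)\otimes\Cp$, and $\log e_a=\langle\omega_a,\log(\cdot)\rangle$. The map $a\mapsto\omega_a$ is $\Z_p$-linear and $G_K$-equivariant, its kernel is the annihilator of $T^\circ$, and its image spans $H^0(X,\Omega^1)\otimes\Cp$ \cite[\S4]{Ta}. Fix a basis $\eta_1,\dots,\eta_g$ of $H^0(X,\Omega^1)$ and let $\|\cdot\|$ be the corresponding sup norm.

Suppose $\sigma\in G_K$ acts trivially on $T$ and fixes $P\in J(\Cp)$. Choose $Q_m$ with $Q_0=P$ and $pQ_{m+1}=Q_m$, and define the Kummer symbol
$$
\kappa_a(P,\sigma)=a\bigl((\sigma Q_m-Q_m)_m\bigr)\in\Z_p(1).
$$
It is independent of the $Q_m$ and additive in $a$, $P$ and $\sigma$. As a multiple of $P$ lies in $J_1$, it depends on $a$ only through $a|_{T^\circ}$.

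Finally, identify $\Z_p(1)/p^m$ with $\mu_{p^m}$ and fix an embedding $\mu_{p^\infty}\subset\bar\Q_\ell^\times$. Let $H_{a,m}\subset H^1(X_{p^m})$ be the subspace on which the covering group $J[p^m]$ acts, by transport of structure, through $a\bmod p^m$. It has dimension $2g-2$, or $2g$ if the character is trivial.
\end{notation*}

\begin{theorem}\label{eigen}
Suppose $J/K$ is semistable. There are $N\ge1$ and $c>0$ such that the following hold for all $a\in T^*$, all $m\ge0$ and all $\sigma\in I_K$ that act trivially on $T$.
\begin{enumerate}
\item[(i)] If $\|\omega_a\|>c|p|^m$, then $\sigma^N$ fixes the zeros of $\omega_a$, and every eigenvalue of $\sigma^N$ on $H_{a,m}$ equals $\kappa_a(z,\sigma^N)\bmod p^m$ for some zero $z\in X(\Cp)$ of $\omega_a$.
\item[(ii)] If $\|\omega_a\|\le c|p|^m$, then $\sigma^N$ is unipotent on $H_{a,m}$.
\end{enumerate}
Moreover, for large $m$ the abelian part of the reduction of $\Jac X_{p^m}$ has a non-zero isogeny factor of $p$-rank $0$.
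\end{theorem}

The zeros of $\omega_a$ are usually transcendental over $K$, and the Kummer map has a very large kernel on such points. The second result controls this kernel. Write $\B=(B_{\rm cris}^+)^{\varphi=p}$ for the Banach space in Fontaine's exact sequence
$$
0\longrightarrow\Q_pt\longrightarrow\B\overset{\theta}{\longrightarrow}\Cp\longrightarrow0 .
$$

\begin{theorem}\label{finite}
Let $L/K$ be the extension cut out by a de Rham $\Q_p$-representation $V$ of $G_K$. Suppose $\mu_{p^\infty}\subset L$, and let $G=\Gal(L/K)$.
\begin{enumerate}
\item[(i)] The locally analytic vectors for $G$ in $\B^{G_L}$ form a finite-dimensional $\Q_p$-vector space.
\item[(ii)] If $b\in\B^{G_L}$ and $\theta(b)$ is locally analytic, then so is $b$.
\end{enumerate}
\end{theorem}

Given a common constituent at each level, Theorem \ref{eigen} makes two Kummer symbols equal. Theorem \ref{finite} then says that a certain difference of abelian integrals has a finite-dimensional Galois span. Along a one-parameter subgroup of the Galois group this difference is an exponential polynomial, which forces an algebraic relation between the two curves.

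\begin{remark}
Over finite fields, Cornelissen \cite{Co} and Booher--Voloch \cite{BV} recover a curve from abelian $L$-functions, given an identification of the character groups that matches them. Voloch \cite{Vo} considers equivariant isogenies between Jacobians of covers. Over $p$-adic fields, Mochizuki \cite{Mo} recovers morphisms from homomorphisms of pro-$p$ fundamental groups. In all of these the covering groups are compared from the start. Theorems \ref{maps} and \ref{iso} use only abstract representations of $I_K$, one level at a time. The idea of reaching the curve through Hodge--Tate differentials is Mochizuki's.

That a cyclic cover of large $p$-power degree acquires new components near the zeros of a differential is known from Fermat curves \cite{CM} and from Lepage's work on $\Z_p(1)$-torsors \cite{Le}. It is a form of stationary phase, cf.\ \cite{Ram}. Theorem \ref{eigen} is a version that is uniform in the character. Locally analytic vectors in period rings are studied in \cite{BC,Por,Poy,St}. Our proof of Theorem \ref{finite} carries over to the Fargues--Fontaine curve Hartshorne's argument \cite{Ha} for formal functions along a subvariety with ample normal bundle. The transcendence arguments are those of Ostrowski and Ax \cite{Ax}.

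The results are confined to curves. They do not settle the conjectures on independence of $\ell$ and weight-monodromy in higher degree that appear in \cite{DD2}.
\end{remark}

\section*{Proof of Theorem \ref{eigen}}

We work with Berkovich spaces over $\Cp$ \cite[Ch.~4]{Be}. As $g\ge1$, two discs in $X^\an$ that meet are nested.

We first choose uniform local coordinates. The affinoids $U_i=\{|\eta_j/\eta_i|\le1\text{ for all }j\}$ cover $X^\an$, and $\partial=d/\eta_i$ is a bounded derivation on $U_i$. For a fixed small $\pi\in K^\times$ and any $P\in U_i(\Cp)$, the flow $\iota_P(u)=\exp(u\pi\partial)(P)$ is defined for $|u|\le1$. For $\omega\in H^0(X,\Omega^1)\otimes\Cp$ put
$$
\phi(u)=\langle\omega,\log(\iota_P(u)-P)\rangle=\sum_{n\ge1}c_nu^n,
\qquad c_n=\frac{\pi^n}{n!}\,\partial^{n-1}(\omega/\eta_i)(P).
$$
Taking $\omega=\eta_i$ gives $\phi=\pi u$, so $\iota_P$ embeds the unit disc. A non-zero $\omega$ vanishes to order at most $2g-2$. Hence the matrix $(\partial^{n-1}(\eta_j/\eta_i))_{n<2g,\,j\le g}$ has rank $g$ everywhere on $U_i$, and has a left inverse over $\cO(U_i)$. So, for $\pi$ small, there is $0<\delta\le1$ independent of $P$ and $\omega$ with
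\begin{equation}\label{coeff}
|c_n|\le\|\omega\|\ \text{ for all }n,\qquad \max_{n<2g}|c_n|\ge\delta\|\omega\|.
\end{equation}
By quasi-compactness we may also assume that all $\iota_P(u)-P$ lie in a subgroup of $J_1$ on which $e_a=\exp\langle\omega_a,\log(\cdot)\rangle$ for every $a\in T^*$.

(i) Let $\omega=\omega_a$. We will take $c$ large; since $\|\omega_a\|$ is bounded on $T^*$, this makes $m$ large. Replacing $(a,m)$ by $(a/p,m-1)$ while possible, we may assume that $\chi=a\bmod p^m$ has order $p^m$. Let $Z=X_{p^m}/\ker\chi$, a $\mu_{p^m}$-torsor over $X$. Then $H_{a,m}$ is the $\chi$-part of $H^1(Z)$. The corresponding torsor on $J$ is translation invariant, and over $J_1$ it is the torsor of $p^m$th roots of $e_a$. So over the disc $\iota_P$, the cover $Z$ is
$$
w^{p^m}=\exp\phi(u).
$$

Call a type 2 point $y\in Z^\an$ \emph{faithful} if its stabiliser in $\mu_{p^m}$ acts faithfully on its residue curve $C_y$. Let $y$ be faithful, with image $x\in X^\an$. All but finitely many of the open discs attached to $y$ are disjoint from their translates. So there is an open disc $D\subset X^\an$ with boundary point $x$ over which $Z$ splits. Pick $P\in D(\Cp)$ and use the coordinate $u$ at $P$.

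On any disc $|u|\le\rho$ inside $D$, the function $f=\exp(\phi/p^m)$ is an analytic unit, so $|f'/f|\le\rho^{-1}$. That is,
\begin{equation}\label{split}
|nc_n|\rho^n\le|p|^m\quad\text{for all }n.
\end{equation}
With \eqref{coeff} this gives $\delta\,|(2g-1)!|\,\rho^{2g-1}<1/c$. For $c$ large it follows that $D=\{|u|<\rho\}$ for some $\rho\le|p|\delta$ satisfying \eqref{split}, and $x$ is the Gauss point of $|u|\le\rho$. Let $D^+=\{|u|\le\rho/|p|\}$. We make three claims.

(a) \emph{There is $k$, depending only on $p$ and $g$, such that $Z/\mu_{p^k}$ splits over $D^+$.}
The radius of $D^+$ is at most $\delta$, so by \eqref{coeff} the norm of $\phi$ on $D^+$ is attained by a term with $n<2g$. By \eqref{split} it is at most $|p|^{m-2g+1}/|(2g-1)!|$. So $\exp(\phi/p^{m-k})$ converges on $D^+$ for a suitable $k$.

(b) \emph{$C_y$ has $p$-rank $0$. If the stabiliser of $y$ is trivial, then $y$ lies on no loop of $Z^\an$.}
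We use Dwork's transfer argument. The functions $f^{(n)}/(n!f)$ are polynomials in the derivatives of $\phi$, and are bounded by $\rho^{-n}$ on $D$. They therefore satisfy the same bound on $|u|\le\rho$. By Taylor expansion, $Z$ splits over every open disc of radius $\rho$ in $|u|\le\rho$. Hence $C_y$ is a cyclic $p$-power cover of $\mathbb P^1$ unramified over $\mathbb A^1$, and has $p$-rank 0 by the Deuring--Shafarevich formula. If the stabiliser is trivial, all but one of the directions at $y$ lead into open discs, so no loop passes through $y$.

(c) \emph{If $C_y$ has positive genus, then $\omega$ has a zero in $D^+$.}
Otherwise $\phi'$ has no zero there, so $|nc_n|(\rho/|p|)^{n-1}<|c_1|$ for $n\ge2$. As $|p|^{n-1}\le|n|$, we get $|c_n|\rho^n<|c_1|\rho$. Then $\exp\phi$ is a coordinate on $|u|\le\rho$. The preimage of this disc in $Z$ embeds in the $w$-line, and has no point of positive genus.

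Now $H^1(Z)$ has a canonical filtration with graded pieces $H^1(\Gamma)$, $\bigoplus_yH^1(C_y)$ and $H_1(\Gamma)(-1)$, where $\Gamma$ is the skeleton of $Z^\an$. By (b), the subgroup $\mu_p$ fixes every type 2 point on a loop, so it acts trivially on $H_1(\Gamma)$. It also acts trivially on $C_y$ when $y$ is not faithful. Hence $H_{a,m}$ is the $\chi$-part of $\bigoplus H^1(C_y)$, summed over the faithful points of positive genus. For a zero $z$ of $\omega$, let $D_z$ be the union of all discs containing $z$ over which $Z/\mu_{p^k}$ splits. The $D_z$ are pairwise equal or disjoint. By (a) and (c), each of these points $y$ lies above one of them.

As $\sigma$ fixes $\omega$, the element $\tau=\sigma^{(2g-2)!}$ fixes each $z$ and preserves $D_z$. It acts on the fibre of $Z$ above $z$ as $\zeta=\kappa_a(z,\tau)\bmod p^m$. So $\gamma=\zeta^{-1}\tau$ preserves the preimage $W\subset Z^\an$ of any one sheet of $Z/\mu_{p^k}$ over $D_z$. Let $C_W$ be the disjoint union of the $C_y$ for faithful $y\in W$ of positive genus. The contribution of $D_z$ to $H_{a,m}$ is $\gamma$-equivariantly isomorphic to the $\chi|_{\mu_{p^k}}$-part of $H^1(C_W)$.

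Since $\tau$ is in inertia, $\gamma$ acts on $C_W$ by an $\bar\F_p$-automorphism, which commutes with $\mu_{p^k}$ and has finite order on cohomology. The sum of the eigenspaces of all faithful characters of $\mu_{p^k}$ is the $H^1$ of a $\gamma$-stable isogeny factor of $\Jac C_W$. These eigenspaces have equal dimension, at most $2g-2$. So the eigenvalues of $\gamma$ on them are roots of unity of degree at most $(2g-2)p^k$ over $\Q$, and $\gamma^{N'}$ acts trivially for some $N'$ depending only on $p$ and $g$. Thus $\tau^{N'}$ acts on the contribution of $D_z$ by $\zeta^{N'}=\kappa_a(z,\tau^{N'})\bmod p^m$. This proves (i), for any multiple $N$ of $(2g-2)!\,N'$.

The last assertion of the theorem follows from (b): fix $a$ with $\omega_a\ne0$, and note that $H_{a,m}\ne0$.

(ii) The map $a\mapsto\omega_a$ is injective on the finitely generated module $\Hom(T^\circ,\Z_p(1))$. So there is $r$, independent of $a$ and $m$, such that $\|\omega_a\|\le c|p|^m$ forces $\chi=a\bmod p^m$ to vanish on $p^rT^\circ$. Let $X'=X_{p^r}$, with Tate modules $T'^\circ\subset T'$, and choose a finite Galois extension $E/K$ over which $X'$ has a stable model. The image of $T'^\circ$ in $T$ lies in $T^\circ\cap p^rT=p^rT^\circ$, so the restriction of $\chi$ to $X'$ factors through $T'/T'^\circ$.

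This is the maximal abelian pro-$p$ quotient of the fundamental group of the geometric special fibre. Indeed, the latter is a torsion-free unramified quotient of $T'$, so it kills $T'^\circ$ by \cite[Thm.~4]{Ta}; and both have rank equal to the toric rank plus the $p$-rank of the abelian part. Therefore the pointed cover $X''\to X'$ cut out by $\chi$ extends to an \'etale cover of the stable model over $\cO_{E^{nr}}$, and $I_E$ is unipotent on $H^1(X'')\supset H_{a,m}$. It suffices to take $N$ divisible by $[E:K]$.
\hfill\qed

\section*{Proof of Theorem \ref{finite}}

(i) Let $\g\subset\End V$ be the Lie algebra of the inertia subgroup of $G$, with basis $\xi_1,\dots,\xi_d$, and let $\Theta\in\Cp\otimes\End V$ be the Sen operator. We use the following two facts.
\begin{itemize}
\item (Sen \cite{Sen}) $\Theta$ is $G_K$-invariant, and $\g$ is the smallest $\Q_p$-subspace of $\End V$ whose $\Cp$-span contains $\Theta$. So $\Theta=\sum\lambda_i\otimes\xi_i$, with $\lambda_i$ linearly independent over $\Q_p$.
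\item (Berger--Colmez \cite[Thm.~1.9 and \S6]{BC}) $\sum\lambda_i\,\xi_i(x)=0$ for every locally analytic $x$ in the completion $\hat L$ of $L$.
\end{itemize}

Let $R$ be the ring of elements of $(\BdR^+)^{G_L}$ that are locally analytic modulo every power of $t$. It is stable under $\g$, which acts by derivations. It is closed under division by $t$, and under inversion, whenever the result lies in $\BdR^+$ (cf.\ \cite[Lemme 2.5]{BC}). So $R[1/t]$ is a field.

As a subrepresentation of $\End V$, the space $\g$ is de Rham. Hence $\Theta$ lifts to some $\tilde\Theta\in(\BdR^+\otimes\g)^{G_K}$. Its coordinates span a finite-dimensional representation of $G$, so they lie in $R$, and $\tilde\Theta$ is a derivation of $R$. By the second fact $\tilde\Theta(R)\subset tR$. Thus
$$
\nabla=t^{-1}\tilde\Theta\quad\text{preserves }R .
$$

Recall from \cite[Ch.~8]{FF} that vector bundles on the Fargues--Fontaine curve are given by a finite free module over $B_e=B_{\rm cris}^{\varphi=1}$ with a $\BdR^+$-lattice in its extension to $\BdR$. Every bundle is a sum of the stable bundles $\cO(\lambda)$, $\lambda\in\Q$, and tensor products of semistable bundles are semistable. We have $H^0(\cO)=\Q_p$, and $\cO(1)=(B_et,\BdR^+)$ has $H^0(\cO(1))=\B$.

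Let $\cN$ be the bundle given by $B_e\otimes\g$ and the lattice $\BdR^+\otimes\g+\BdR^+\nabla$. As $\lambda_1\ne0$, this lattice has basis $\nabla,\xi_2,\dots,\xi_d$. The bundle contains $\cO\otimes\g$ with quotient of length one, so it has degree 1 and non-negative slopes: $\cN\cong\cO(1/r)\oplus\cO^{d-r}$. A non-zero map $\cN\to\cO$ would give a non-zero linear form $\g\to\Q_p$ killing $\Theta$, contrary to Sen's theorem. So $\cN\cong\cO(1/d)$, and $\Sym^j\cN$ is semistable of slope $j/d$.

Let $\mathcal U_k$ be the elements of order at most $k$ in the enveloping algebra of $\g$. Expanding by the Leibniz rule, regard the operators
$$
\nabla^{n_1}\xi_2^{n_2}\cdots\xi_d^{n_d},\qquad n_1+\dots+n_d\le k,
$$
as elements of $R[1/t]\otimes\mathcal U_k$. Their leading terms are the monomials in $\nabla,\xi_2,\dots,\xi_d$. So they span a $\BdR^+$-lattice, which together with $B_e\otimes\mathcal U_k$ defines a bundle $\cD_k$, filtered with graded pieces $\Sym^j\cN$ for $0\le j\le k$. All these operators preserve $R$. So for any locally analytic $b\in\B^{G_L}$, the map $\mathcal U_k\to\B$, $u\mapsto ub$, extends to a map of bundles $\cD_k\to\cO(1)$.

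Now let $b_1,\dots,b_n\in\B^{G_L}$ be locally analytic and linearly independent over $\Q_p$. We claim that the resulting map $\cD_k\to\cO(1)^n$ has generic rank $n$ for large $k$. If not, the vectors $(ub_1,\dots,ub_n)$, for $u$ in the enveloping algebra, span a proper $\g$-stable subspace of $R[1/t]^n$. Its reduced echelon basis is killed by $\g$, so there is a non-trivial relation $\sum r_ib_i=0$ with $r_i\in R[1/t]$ killed by $\g$. Modulo each power of $t$, the $r_i$ are fixed by an open subgroup of $I_K$. By Tate's computation of the invariants of $\Cp(j)$ \cite[\S3]{Ta}, they lie in a finite extension $P$ of $P_0=W(\bar\F_p)[1/p]$. But $P\otimes_{P_0}B_{\rm cris}\to\BdR$ is injective \cite{Fo}, and the $b_i$ are independent over $P_0$, as one sees by applying $\varphi$ to a shortest relation. This proves the claim.

The image of $\cD_k$ therefore has rank $n$ and degree at most $n$. It is filtered by quotients of the $\Sym^j\cN$. If these have ranks $n_j$, they have degrees at least $jn_j/d$ by semistability. So $\sum jn_j\le d\sum n_j$, and
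$$
\sum_{j>d}n_j\le\sum_{j>d}(j-d)n_j\le\sum_{j<d}(d-j)n_j .
$$
Since $\sum_{j\le d}n_j\le\dim\mathcal U_d=\binom{2d}d$, we get $n\le(d+1)\binom{2d}d$.

(ii) Take a uniform open subgroup of $G$, with ordered basis $\gamma_1,\dots,\gamma_e$, on which the cyclotomic character $\chi_{\rm cyc}$ is $1\bmod p$. For a multi-index $k$ write $v_k=(\gamma_1-1)^{k_1}\cdots(\gamma_e-1)^{k_e}v$. By Amice's criterion, a vector $v$ of a Banach representation is locally analytic if and only if $\|v_k\|=O(\rho^{|k|})$ for some $\rho<1$.

This holds for $\theta(b)$, and $\theta$ is open. So $b_k=x_kt+O(\rho^{|k|})$ with $x_k\in\Q_p$. If $i$ is the first index with $k_i>0$, and $k'$ is $k$ with $k_i$ lowered by one, then $b_k=(\gamma_i-1)b_{k'}$. Hence
$$
x_k=(\chi_{\rm cyc}(\gamma_i)-1)\,x_{k'}+O(\rho^{|k|}).
$$
By induction $|x_k|=O(\max(\rho,|p|)^{|k|})$, and $b$ is locally analytic.
\hfill\qed

\section*{Proof of Theorem \ref{maps}}

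The hypothesis passes to closed subgroups of $I_K$, so we may enlarge $K$ freely. Assume both Jacobians are semistable, and mark the objects attached to $Y$ with a prime. Let $L$ be generated by $J[p^\infty]$, $J'[p^\infty]$ and the unramified $\Z_p$-extension of $K$. Theorem \ref{finite} applies to $L$; let $G=\Gal(L/K)$. The following lemma is the only place where the reduction of $Y$ matters.

\begin{lemma}\label{generic}
There are $\xi\in\Lie G$ and $a'\in T'^*$ such that $\omega_{a'}$ and $\omega_{\xi a'}$ have no common zero, and $\omega_{a'}$ is not pulled back from a curve over $\Cp$ of genus between $2$ and $g(Y)-1$.
\end{lemma}

\begin{proof}
Extend $\omega$ to a $\Cp$-linear surjection $T'^*\otimes\Cp\to H^0(Y,\Omega^1)\otimes\Cp$. Suppose first that $\omega_{\xi v}$ is a multiple of $\omega_v$ for all $\xi$ and all $v$ with $\omega_v\ne0$. As $g(Y)\ge2$, the multiple is a constant $\lambda(\xi)$. The map $\omega$ is injective on $M=\Hom(T'^\circ,\Q_p(1))$. So $M$ is a vector space over the field $F\subset\Cp$ generated over $\Q_p$ by the $\lambda(\xi)$, and an open subgroup of $G$ acts on it by scalars in $F^\times$. A crystalline character has a single slope, so the formal group of the reduction of $J'$ is isoclinic.

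If this formal group is not multiplicative, the reduction is an abelian variety of $p$-rank 0 with a single slope. It is then supersingular, so isogenous to a power of an elliptic curve. If it is multiplicative, then $M$ is unramified of dimension $g(Y)$, and $\omega$ is bijective on $M\otimes\Cp$. So $F=\Q_p$, and the Frobenius of some finite field $\F_q$ acts on $M$ by a scalar $\alpha$. If $\alpha$ is a root of unity, the reduction is a torus. If not, it is an ordinary abelian variety whose only Frobenius eigenvalues are $\alpha$ and $q/\alpha$, so it is isogenous to a power of an elliptic curve by Honda--Tate theory. In every case $Y$ is exceptional, a contradiction.

So proportionality fails for some $\xi$. The pairs $(v,z)$ with $\omega_v(z)=0$ form a vector bundle over $Y_{\Cp}$, which is irreducible of the same dimension as $T'^*\otimes\Cp$. The condition $\omega_{\xi v}(z)=0$ defines a proper closed subset, because a general $\omega_v$ has simple zeros and is determined by them up to a scalar. Hence $\omega_v$ and $\omega_{\xi v}$ have no common zero for general $v$. By the theorem of de Franchis and Severi, the pulled back forms lie in finitely many proper subspaces. As $T'^*$ is Zariski dense in $T'^*\otimes\Cp$, we are done.
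\end{proof}

Fix such $\xi$ and $a'$.

\smallskip
\emph{Step 1: equality of Kummer symbols.}
For each $m$ in the hypothesis, pick an irreducible $I_L$-constituent of $H'_{a',m}$. It occurs in $H_{a_m,m}$ for some $a_m\in T^*$. Passing to a subsequence, assume $a_m\to a$. Let $S'$ be the set of zeros of $\omega_{a'}$. Let $S$ consist of the base point $0\in X$ and, if $\omega_a\ne0$, the zeros of $\omega_a$. The group $G_L$ permutes these finite sets, and after enlarging $K$ it fixes them pointwise.

Let $\sigma\in I_L$, and take $N$ as in Theorem \ref{eigen} for both curves. For large $m$, case (i) of that theorem applies to $a'$. Comparing an eigenvalue of $\sigma^N$ on the common constituent gives
$$
\kappa_{a'}(z'_m,\sigma^N)\equiv\kappa_{a_m}(z_m,\sigma^N)\mod p^m,
$$
where $z'_m\in S'$, and $z_m$ is either $0$ or a zero of $\omega_{a_m}\ne0$, fixed by $\sigma^N$. Along a subsequence $z'_m=z'$ is constant.

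If $\omega_a\ne0$, we may assume that $z_m$ converges to some $z\in S$. Using the exponential map, $z_m-z$ is $p^j$ times a $\sigma^N$-invariant point, with $j\to\infty$. So the right-hand side tends to $\kappa_a(z,\sigma^N)$. If $\omega_a=0$, then $a_m|_{T^\circ}\to0$ and the right-hand side tends to $0=\kappa_a(0,\sigma^N)$.

Thus $I_L$ is covered by the kernels of the finitely many continuous homomorphisms $\kappa_a(z,\cdot)-\kappa_{a'}(z',\cdot)\colon G_L\to\Z_p(1)$. One of these kernels meets $I_L$ in an open subgroup. As $\Z_p(1)$ is torsion-free and $G_L/I_L$ has order prime to $p$, we conclude that for some $z\in S$ and $z'\in S'$,
\begin{equation}\label{kummer}
\kappa_a(z,\sigma)=\kappa_{a'}(z',\sigma)\qquad\text{for all }\sigma\in G_L .
\end{equation}

\emph{Step 2: a difference of abelian integrals.}
We claim that the $G$-conjugates of
$$
h=\langle\omega_a,\log z\rangle-\langle\omega_{a'},\log z'\rangle\in\hat L
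$$
span a finite-dimensional $\Q_p$-vector space. Choose $n\ge1$ with $nz\in J_1$ and $nz'\in J'_1$, and compatible $p$-power division points $Q_m\in J_1$ of $nz$ and $Q'_m\in J_1'$ of $nz'$. The principal units $x_m=e_a(Q_m)/e_{a'}(Q'_m)$ satisfy $x_{m+1}^p=x_m$, and they are fixed by $G_L$ by \eqref{kummer}. So the logarithm of the Teichm\"uller lift of $(x_m)_m$ is an element $b\in\B^{G_L}$, with $\theta(b)=\log x_0=nh$.

The locally analytic vectors of $\hat L$ form a field \cite[Lemme 2.5]{BC}. It contains the coordinates of $\omega_a$ and $\omega_{a'}$, which lie in finite-dimensional representations of $G$. By the implicit function theorem it is algebraically closed in $\hat L$, so it contains the coordinates of $z$ and $z'$. As $\log$ is locally analytic and Galois equivariant, $h$ is locally analytic too. The claim now follows from Theorem \ref{finite}.

\smallskip
\emph{Step 3: transcendence.}
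For a locally analytic $x\in\hat L$ write $x(s)=\exp(s\xi)(x)\in\Cp[[s]]$. This defines a field embedding into $\Cp((s))$. Let $\cF\subset\Cp((s))$ consist of the elements that are algebraic over $\Cp(s,e^{\lambda s}:\lambda\in\Cp)$. It is stable under $d/ds$, with constants $\Cp$. If $x$ lies in a finite-dimensional representation, then $x(s)$ is an exponential polynomial. So $\cF$ contains $h(s)$ and the coordinates of $\omega_a(s)$ and $\omega_{a'}(s)$, and therefore $z(s)\in X(\cF)$ and $z'(s)\in Y(\cF)$. Write $z^*$ and $z'^*$ for pullback of forms to $\Omega^1_{\cF/\Cp}$ along these two points.

For a pair $\nu=(\alpha,\alpha')$ of regular forms on $X_{\Cp}$ and $Y_{\Cp}$, set
$$
I(\nu)=\langle\alpha,\log z(s)\rangle-\langle\alpha',\log z'(s)\rangle\in\Cp[[s]].
$$
Its derivative is the contraction of $z^*\alpha-z'^*\alpha'$ with $d/ds$, and lies in $\cF$. Let $\Lambda$ be the $\Cp$-vector space of those $\nu$ with $I(\nu)\in\cF$, and let $\nu_1,\dots,\nu_r$ be a basis of a complement.

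The $I(\nu_i)$ are linearly independent over $\cF$ modulo $\cF$. Indeed, take a shortest relation with one coefficient equal to 1. Differentiating it shows that all its coefficients are constant, contrary to the choice of the $\nu_i$. Now $h(s)\in\cF$ is the value of the $\cF$-linear extension of $I$ on $(\omega_a(s),\omega_{a'}(s))$. So this pair lies in $\Lambda\otimes\cF$, and its first two Taylor coefficients give
\begin{equation}\label{pairs}
(\omega_a,\omega_{a'})\in\Lambda,\qquad(\omega_{\xi a},\omega_{\xi a'})\in\Lambda .
\end{equation}

Next, we claim that $z^*\alpha=z'^*\alpha'$ for all $\nu=(\alpha,\alpha')\in\Lambda$. The function $I(\nu)$ and the points $z(s),z'(s)$ are defined over a finite extension $\cF_0\subset\cF$ of some $\Cp(s,y_1,\dots,y_k)$, where $y_i=e^{\mu_is}$ and the $\mu_i$ are linearly independent over $\Q$. Here $s,y_1,\dots,y_k$ are algebraically independent. So the closed forms $dy_i/y_i-\mu_i\,ds$ are a basis of the annihilator of $d/ds$ in $\Omega^1_{\cF_0/\Cp}$, and
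$$
z^*\alpha-z'^*\alpha'-dI(\nu)=\sum_if_i\,(dy_i/y_i-\mu_i\,ds),\qquad f_i\in\cF_0 .
$$
A closed form that annihilates $d/ds$ has zero Lie derivative along it. Applying this to both sides shows that the $f_i$ are constant. Hence
$$
z^*\alpha-z'^*\alpha'=df+\sum_j\beta_j\,du_j/u_j,
$$
with $f\in\cF_0$, $u_j\in\cF_0^\times$, and $\beta_j\in\Cp$ linearly independent over $\Q$. The left-hand side is a regular form on a smooth projective model of $\cF_0$. Restrict it to the normalisation of any projective curve meeting the open set where $f$ and the $u_j^{\pm1}$ are regular. Its residues vanish, so the $u_j$ have no zeros or poles and are constant. Then $df$ is regular, so it is zero. The form thus vanishes on all such curves, which proves the claim.

\smallskip
\emph{Step 4: the morphism.}
The point $z'(s)$ is a zero of $\omega_{a'}(s)$. If it were constant, it would be a common zero of $\omega_{a'}$ and $\omega_{\xi a'}$. So it defines an embedding $\Cp(Y)\subset\cF$. By \eqref{pairs} and the claim,
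$$
z^*\omega_a=z'^*\omega_{a'}\ne0,\qquad z^*\omega_{\xi a}=z'^*\omega_{\xi a'} .
$$
In particular $z(s)$ is not constant either, and defines an embedding $\Cp(X)\subset\cF$. The non-constant function $x=\omega_{\xi a'}/\omega_{a'}$ and the function $y=\omega_{a'}/dx$ then lie in both $\Cp(X)$ and $\Cp(Y)$. The forms $\omega_{a'}=y\,dx$ and $\omega_{\xi a'}=xy\,dx$ are pulled back from independent regular forms on the curve with function field $\Cp(x,y)$, which therefore has genus at least 2. By Lemma \ref{generic} this curve is $Y$. So $\Cp(Y)\subset\Cp(X)$. This gives a non-constant morphism $X\to Y$ over $\Cp$, and hence one over $\bar K$.
\hfill\qed

\section*{Proof of Theorem \ref{iso}}

(i) For any curve, $I_K$ acts on the kernel of the monodromy operator on $H^1$ through a finite quotient and with rational character, and the operator has square zero \cite[IX]{SGA7}. The number $d(\cdot/F)$ is the dimension of the $I_F$-invariants of this kernel, and every open subgroup of $I_K$ is some $I_F$. By Artin's theorem on rational characters, these numbers determine the kernel as a representation of $I_K$. The quotient of $H^1$ by the kernel embeds in the kernel, so they determine the set of constituents of $H^1$.

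Theorem \ref{maps} now gives a non-constant map $X\to Y$. Then $\Jac Y$ is an isogeny factor of $\Jac X$ over $\bar K$, so $X$ is not exceptional either, and there is also a non-constant map $Y\to X$. By Riemann--Hurwitz both are isomorphisms.

(ii) We first show that isomorphisms descend.

\begin{lemma}\label{descent}
Let $X,Y$ have genus $g$, let $e=84(g-1)$ and let $n>e^2\cdot e!$. If $X_n\cong Y_n$ over $\bar K$, then $X\cong Y$ over $\bar K$.
\end{lemma}

\begin{proof}
Let $Z=X_n=Y_n$, let $A,A'\subset\Aut Z$ be the two covering groups, and let $H=\langle A,A'\rangle$. By the Hurwitz bound $A$ and $A'$ have index at most $e$ in $H$. So $A\cap A'$ is a central subgroup of index $i\le e^2$, and the transfer shows that $\gamma\mapsto\gamma^{i\cdot e!}$ is a homomorphism $H\to A\cap A'$. Stabilisers of points meet $A$ trivially, so they have order at most $e$ and lie in the kernel. The image is therefore the group of an unramified abelian cover of $Z/H$. It contains $(i\cdot e!)A$, which needs $2g$ generators. Hence $Z/H$ has genus at least $g$. Both $X$ and $Y$ cover it, so both are isomorphic to it.
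\end{proof}

Next we find a cover of $Y$ that is not exceptional. Let $q\ne p$ be a large prime. We claim that the reduction of $\Jac Y_q$ has a toric part or positive $p$-rank. This is clear if that of $\Jac Y$ has a toric part. If $Y$ has potentially good reduction, it follows from a theorem of Raynaud \cite[Thm.~4.3.1]{Ray}: a smooth projective curve of genus at least 2 over $\bar\F_p$ has, for every large prime $q$, an \'etale cyclic cover of degree $q$ with ordinary Prym variety. In the remaining case the stable reduction of $Y$ is a tree with $r\ge2$ components of positive genus. The dual graph of its cover induced by $[q]$ has Euler characteristic at most $q^{2g}(1-r+r/q^2)\le0$, so it contains a cycle. This proves the claim.

By the last assertion of Theorem \ref{eigen}, for large $m$ the reduction of $\Jac Y_{q,p^m}$ also has a non-zero abelian factor of $p$-rank 0. So $Y_{q,p^m}$ is not exceptional, and (i) gives $X_{q,p^m}\cong Y_{q,p^m}$ over $\bar K$. The genus of $X_n$ is a strictly increasing function of the genus of $X$, so $X$ and $Y$ have the same genus. Taking $q$ and then $m$ large enough, two applications of Lemma \ref{descent} give $X_q\cong Y_q$ and $X\cong Y$.
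\hfill\qed

\section*{An example}

Let $K=\Q_5$. For $c\in1+5\Z_5$ consider the genus 2 curve
$$
X^{(c)}\colon\ y^2=(x^2-5)(x^3+c),
$$
with base point at infinity. Its reduction $y^2=x^2(x^3+1)$ has one split node, and its normalisation is an elliptic curve with 6 points over $\F_5$. So $X^{(c)}$ is semistable with Euler factor
$$
(1-T)(1+5T^2),
$$
and its Weil--Deligne representation does not depend on $c$. No Frobenius trace on $H^1(X^{(c)})$, over any extension of $\Q_5$, tells two of these curves apart.

The Jacobian reduces to an extension of an elliptic curve by $\mathbb G_m$, so the curves are not exceptional. An isomorphism $X^{(c)}\to X^{(1)}$ induces a M\"obius map that is determined by where it sends $\pm\sqrt5$ and $\infty$ among the six branch points of $X^{(1)}$. So there is such an isomorphism for only finitely many $c$. For any other $c$, Theorem \ref{maps} shows that for every sufficiently large $m$, some irreducible representation of inertia occurs in $H^1(X^{(1)}_{5^m})$ and not in $H^1(X^{(c)}_{5^m})$.

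\begin{remark}
We finish with the limits of the results.

No finite set of covers is enough. For fixed $m$, the representation $H^1(X^{(c)}_{5^m})$ above is locally constant in $c$ by \cite{Ki}, so the level needed tends to infinity as $c\to1$.

The isomorphism in Theorem \ref{iso} need not be defined over $K$, since an unramified twist of a pointed curve leaves all the degrees unchanged. The characteristic must be 0: over $\F_q((t))$, a curve and its Frobenius twist have the same \'etale covers with the same $\ell$-adic representations, and are in general not isomorphic.

We do not know whether Theorem \ref{maps} and Theorem \ref{iso}(i) hold for exceptional $Y$. For a Mumford curve, for instance, the zeros of $\omega_a$ are algebraic over $K$, so they do not move under the Galois group and Step 4 fails.
\end{remark}

\end{document}
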